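\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\xd}{\mathrm{d}}
\newcommand{\pa}{\partial}
\newcommand{\br}{\mathbf{r}}
\newcommand{\ve}{\varepsilon}
\newcommand{\inte}{\operatorname{int}}

\begin{document}
\title{\bf Contact Hamiltonian dynamics:\\ periodic orbits in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We extend the three-dimensional Weinstein conjecture from Reeb vector fields to general contact vector fields, whose Hamiltonians are sections of a line bundle and may vanish. We prove that every contact vector field on a closed three-manifold has a zero or a closed orbit, unless the manifold is a connected sum of graph manifolds and contains a non-separating incompressible torus. In particular, the Seifert conjecture is true for contact vector fields on $S^3$, on all rational homology spheres, and on all hyperbolic three-manifolds. It also holds on Seifert manifolds with nonzero Euler number. No coorientability, genericity, or Diophantine condition is assumed. The proof combines a long-time stability estimate near the zero level of the Hamiltonian with embedded contact homology. Examples show that the conclusion fails on the three-torus and on some higher-dimensional spheres.
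\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{Reeb vector field} of a contact form $\lambda$ on a manifold $M$ is defined by
$$\lambda(R)=1\,,\qquad i_R\xd\lambda=0\,,$$
and the classical \emph{Weinstein conjecture} \cite{Weinstein:1979} asserts that $R$ has a closed orbit if $M$ is closed. In dimension three this was proved by Hofer \cite{Hofer:1993} for $S^3$ and in several other cases, and by Taubes \cite{Taubes:2007} in general; see \cite{Hutchings:2026} for a recent survey. For arbitrary nowhere vanishing vector fields on $S^3$ the same statement, known as the \emph{Seifert conjecture}, is false by the work of K.~Kuperberg \cite{Kuperberg:1994}.

Contact mechanics deals with a class of flows lying between these two. A \emph{contact vector field} is a vector field $X$ whose flow preserves a contact distribution $C\subset\sT M$. Such flows are used to model dissipative systems \cite{Bravetti:2017,deLeon:2019}. Grabowska and Grabowski \cite{Grabowska:2022,Grabowska:2022a} have developed the Hamiltonian and Lagrangian formalisms for them without choosing a contact form, with the Hamiltonian understood as a section $h$ of a line bundle, in our notation $\sT M/C$. Reeb vector fields correspond exactly to nowhere vanishing sections. They preserve a volume, so they do not describe dissipation. Moreover, if $C$ is not coorientable, as for the projectivized cotangent bundle of a surface, then every Hamiltonian vanishes somewhere and there are no Reeb vector fields at all.

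It is therefore natural to ask whether every contact Hamiltonian system on a closed manifold has a \emph{periodic orbit}, by which we always mean a zero or a closed trajectory. The answer is negative on the three-torus (Example \ref{ex:torus}). As far as we know, it has not been known for $S^3$, even with the standard contact structure.

The difficulty lies in the zero level $\Sigma=h^{-1}(0)$. If there are no periodic orbits, then $\Sigma$ consists of invariant tori with irrational rotation numbers, and on each component of $M\setminus\Sigma$ the field $X$ is the Reeb field of a form which blows up at the boundary and has infinite volume. The closest earlier results concern contact forms which are smooth up to an invariant boundary: Etnyre and Ghrist \cite{Etnyre:2002} treated solid tori, and Hutchings and Taubes \cite{Hutchings:2009}, in their work on stable Hamiltonian structures, collapsed linear boundary tori to elliptic orbits. This cannot be done here. The flow on $\Sigma$ need not be smoothly linearizable, and we have no invariant tori near $\Sigma$ along which to cut. Reeb flows of another class of singular forms were studied by Miranda and Oms \cite{Miranda:2021}, and irrational invariant tori of smooth Reeb flows by Hryniewicz and Le Calvez \cite{Hryniewicz:2026}.

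In the present paper we prove the following (Theorem \ref{main}).

\medskip\noindent
\emph{If a closed connected contact three-manifold $M$ carries a contact vector field without periodic orbits, then $M$ contains a non-separating incompressible torus and is a connected sum of graph manifolds. If $M$ is Seifert fibred, then its Euler number vanishes.}

\medskip\noindent
Thus periodic orbits always exist on rational homology spheres, on manifolds with a hyperbolic piece, and on $\mathbb{P}\sT^*Q$ for closed surfaces $Q$ with $\chi(Q)\neq0$. The result is not a complete classification: we do not decide which of the remaining manifolds, apart from the three-torus, carry such a flow.

The main step is to replace $X$ by a Reeb field. Cutting off the singular form creates closed orbits, and one has to show that those which travel far from $\Sigma$ are too long to be detected by the spectral invariants of embedded contact homology (ECH). A direct cut-off does not obviously achieve this, since it enlarges the spectral invariants as well. We cut off in coordinates which depend on the time scale, and we control the trajectories by a distortion argument in the spirit of Schwartz \cite{Schwartz:1963}, sharpened by a theorem of Douady and Yoccoz \cite{Douady:1999}. The idea of playing the Weyl law for ECH against a lower bound for the area of holomorphic curves comes from \cite{CH:2016,CHP:2019}.

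In section \ref{sec:zero} we describe the zero level of a contact Hamiltonian, and in section \ref{sec:near} the dynamics near it. The Reeb field replacing $X$ is constructed in section \ref{sec:reeb}. In section \ref{sec:ech} we derive two topological obstructions to the absence of periodic orbits, and in section \ref{sec:main} we prove the main theorem and discuss its consequences.

\section{Contact Hamiltonians and their zero levels}\label{sec:zero}

All objects are smooth, and $\T^2=\R^2/\Z^2$. Let $(M,C)$ be a contact three-manifold. The map $X\mapsto h=X\bmod C$ identifies contact vector fields with sections of $\sT M/C$. If $\lambda$ is a local contact form with Reeb field $R$, then $h$ is represented by the function $H=\lambda(X)$, and $X=X_H$ is determined by
\begin{equation}\label{e:ham}
\lambda(X_H)=H\,,\qquad i_{X_H}\xd\lambda=R(H)\lambda-\xd H\,.
\end{equation}
This differs by a sign from the convention of \cite{Grabowska:2022a}. Where $H\ne0$, the field $X_H$ is the Reeb field of $\lambda/H$. Our local model is $\T^2\times\R$ with coordinates $(x,y,u)$ and the contact form $\eta=\xd y-u\,\xd x$. There
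\begin{equation}\label{e:XH}
X_H=-H_u\,\pa_x+(H-uH_u)\,\pa_y+(H_x+uH_y)\,\pa_u\,,\qquad \mathcal{L}_{X_H}\eta=H_y\,\eta\,.
\end{equation}

\begin{proposition}\label{p:zero}
Near any of its points at which $X\neq0$, the zero level $\Sigma=h^{-1}(0)$ is a regular level surface, transverse to $C$, and $X$ spans $\sT\Sigma\cap C$. A compact component of $\Sigma$ without periodic orbits is a two-sided torus.
\end{proposition}
\begin{proof}
At such a point $X$ is a nonzero vector of $C$. By (\ref{e:ham}), $\xd H|_C=-i_X\xd\lambda|_C\neq0$ and $\xd H(X)=0$. A compact component without zeros of $X$ is a torus or a Klein bottle, and a nonsingular flow on the Klein bottle has a closed orbit \cite{Kneser:1924}. Finally, contact three-manifolds are orientable, so tori in them are two-sided.
\end{proof}

\begin{definition}
A \emph{chamber} of $X$ is a compact connected three-dimensional submanifold $N\subset M$ with nonempty boundary such that $N\cap\Sigma=\pa N$. It is \emph{aperiodic} if it contains no periodic orbit of $X$.
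\end{definition}

Here $X$ only needs to be defined near $N$. The field $X$ coorients $C$ in the interior of $N$, hence on a neighbourhood of $N$. An aperiodic chamber is invariant, and its boundary consists of tori $\Sigma_1,\dots,\Sigma_k$.

\begin{proposition}\label{p:coord}
Near each boundary torus $\Sigma_i$ of an aperiodic chamber there are coordinates $(x,y,u)\in\T^2\times\R$ in which $C=\ker\eta$, $N=\{u\le F(x,y)\}$ for a function $F$ on $\T^2$, and $\xd x(X)>0$ on $\Sigma_i$.
\end{proposition}
\begin{proof}
A flow on a torus without periodic orbits has a closed transversal which meets all trajectories (see e.g.\ \cite{Hryniewicz:2026}). So there are coordinates $(x,y)$ on $\Sigma_i$ with $\xd x(X)>0$. Extend them so that they are constant along a vector field which belongs to $C$ and is transverse to $\Sigma_i$. Then $C=\ker(\xd y-u\,\xd x)$ near $\Sigma_i$ for some function $u$, and the contact condition says that $(x,y,u)$ are coordinates. The torus is a graph $u=F(x,y)$. If $N$ lies on the wrong side, we replace $(y,u)$ by $(-y,-u)$.
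\end{proof}

We call such coordinates \emph{adapted}. By (\ref{e:XH}), $H=\eta(X)$ satisfies $H_u<0$ on $\Sigma_i$, so $H>0$ on the side of $N$. The trajectories of $X$ on $\Sigma_i$ project to those of
$$v=\pa_x+F\pa_y\,.$$
Let $\varphi^t$ be the flow of $v$, and put $y_t=y\circ\varphi^t$ on the universal cover. The return map $f$ of the circle $x=0$ has an irrational rotation number $\rho=\rho_i$, and there is $c_0>0$ such that
\begin{equation}\label{e:rot}
|y_t-y-\rho t|\le c_0\quad\text{for all } t\,.
\end{equation}
The class $\br_i=(1,\rho_i)\in H_1(\Sigma_i;\R)$ will be called the \emph{asymptotic direction} of $\Sigma_i$. Up to a positive factor it does not depend on the coordinates.

\begin{example}\label{ex:torus}
Let $M=\mathbb{P}\sT^*\T^2=\T^2\times(\R/\pi\Z)$, with the non-coorientable contact structure $C=\ker(\cos\vartheta\,\xd x+\sin\vartheta\,\xd y)$. For irrational $\rho$ the contact vector field $\pa_x+\rho\,\pa_y$ has no periodic orbits. Its zero level is a single non-separating torus. In the cooriented double cover there are two chambers $\T^2\times[0,1]$, and the two boundary tori of each have the same asymptotic direction.
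\end{example}

\section{Dynamics near an irrational torus}\label{sec:near}

In this section we fix one boundary torus $\Sigma_i$ of an aperiodic chamber and work in adapted coordinates.

\subsection{Distortion on the torus}

Consider the following functions and operators on $\T^2$:
$$D_t=\pa_y y_t=\exp\int_0^tF_y\circ\varphi^\tau\,\xd\tau\,,\qquad S_T=\int_0^TD_t\,\xd t\,,\qquad P_tb=(b\circ\varphi^t)\,D_t\,.$$
The operators $P_t$ form a one-parameter group with generator $\mathcal{P}=v+F_y$. Since $D_t=P_t1$, we have
\begin{equation}\label{e:PS}
\mathcal{P}S_T=D_T-1=\pa_TS_T-1\,.
\end{equation}

We use two known properties of a smooth circle diffeomorphism $f$ with irrational rotation number. The first is Denjoy's inequality \cite{Herman:1979}: $\log(f^q)'$ is bounded uniformly for all denominators $q$ of the convergents of $\rho$. The second is due to Douady and Yoccoz \cite{Douady:1999}: a finite positive measure $\nu_0$ satisfying $\nu_0(f(E))=\int_Ef'\,\xd\nu_0$ for all Borel sets $E$ is a multiple of the Lebesgue measure. The next lemma is a dual form of the latter fact (cf.\ \cite{Navas:2013}).

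\begin{lemma}\label{l:coh}
For every smooth function $e$ on $\T^2$ with $\int e\,\xd x\,\xd y=0$ and every $\ve>0$, there is a smooth function $b$ with $|\mathcal{P}b-e|<\ve$.
\end{lemma}
\begin{proof}
By the Hahn--Banach theorem, it is enough to show that a signed measure $\nu$ which annihilates all functions $\mathcal{P}b$ is a multiple of $\xd x\,\xd y$. Such a measure satisfies $\int P_tb\,\xd\nu=\int b\,\xd\nu$. The same is then true for its positive and negative parts, so we may assume $\nu\ge0$. Pull $\nu$ back by the covering $(t,y)\mapsto\varphi^t(0,y)$ and divide the result by $D_t(0,y)$. We get a measure on $\R\times S^1$ which is invariant under translations in $t$, hence of the form $\xd t\otimes\nu_0$. Invariance of the pull-back under deck transformations gives $\nu_0(f(E))=\int_Ef'\,\xd\nu_0$. So $\nu_0$ is a multiple of $\xd y$, and $\nu$ is a multiple of $\xd x\,\xd y$.
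\end{proof}

\begin{lemma}\label{l:dist}
As $T\to\infty$, we have $S_T\to\infty$ and $\pa_yS_T/S_T^2\to0$, uniformly on $\T^2$.
\end{lemma}
\begin{proof}
By Denjoy's inequality, the integrals $\int_0^\infty D_t\,\xd t$ and $\int_{-\infty}^0D_t\,\xd t$ diverge at every point, and by Dini's theorem they diverge uniformly. This proves the first claim. Since $D_{t+\tau}=(D_\tau\circ\varphi^t)D_t$, it also shows that for every $n$ there is $t_0$ with
$$\int_t^{t+t_0}D_\tau\,\xd\tau\ge nD_t\,,\qquad \int_{t-t_0}^{t}D_\tau\,\xd\tau\ge nD_t\,.$$
Hence $D_t\le S_T/n$ whenever $0\le t\le T$ and $T\ge2t_0$.

Given $\ve>0$, choose $b$ with $|\mathcal{P}b-F_{yy}|<\ve$. For such $t$ and $T$,
$$|\pa_y\log D_t|=\Big|\int_0^tP_\tau F_{yy}\,\xd\tau\Big|\le|P_tb-b|+\ve S_T\le\Big(\frac{2\max|b|}{n}+\ve\Big)S_T\,.$$
Multiplying by $D_t$ and integrating, we get $|\pa_yS_T|\le(2\max|b|/n+\ve)S_T^2$. It remains to take $n$ large.
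\end{proof}

\subsection{Long-time stability}

We regard $S_T$ as a function of $(x,y,u)$ which does not depend on $u$, and we restrict attention to a compact coordinate neighbourhood of $\Sigma_i$ in $N$. It is essential that the constant $B$ below can be arbitrarily large.

\begin{proposition}\label{p:stab}
Let $B>0$ and let $\mathcal{V}$ be a neighbourhood of $\Sigma_i$ in $N$. If $T$ is large enough, then every trajectory of $X$ starting at a point where $HS_T\le B$ stays in $\mathcal{V}$ until $x$ has increased by $T/2$.
\end{proposition}
\begin{proof}
Near $\Sigma_i$ we can use $s=H$ as a coordinate in place of $u$, so that
$$u=\mathcal{F}(x,y,s)=F+F_1s+O(s^2)\,.$$
Parameterize the trajectory by the increment $t$ of $x$. Formula (\ref{e:XH}) gives $X(H)=HH_y$, and therefore
$$y'=\mathcal{F}-s\mathcal{F}_s=F+O(s^2)\,,\qquad s'=s\mathcal{F}_y=F_y\,s+(\pa_yF_1)\,s^2+O(s^3)\,.$$
Put $\ve=1/(12B)$. By Lemma \ref{l:coh} there is $b$ with $|\mathcal{P}b+\pa_yF_1|<\ve$. The function $\tilde s=s+bs^2$ satisfies
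$$\tilde s'=F_y\,\tilde s+(\mathcal{P}b+\pa_yF_1)\,s^2+O(s^3)\,.$$
So there are $s_0,c>0$ such that the set $\{0\le s\le s_0\}$ lies in $\mathcal{V}$, and on this set
$$s/2\le\tilde s\le2s\,,\qquad|\tilde s'-F_y\tilde s|\le2\ve\tilde s^2\,,\qquad|y'-F|\le c\tilde s^2\,.$$
By Lemma \ref{l:dist}, for large $T$ and all $t\in[0,T/2]$ the function $S=S_{T-t}$ satisfies
$$S>4B/s_0\,,\qquad|S_y|/S^2\le1/(18cB^2)\,.$$

Consider $V(t)=\tilde s\,S_{T-t}$ along the trajectory. Initially $s<s_0$ and $V\le2B$. As long as $s\le s_0$, equation (\ref{e:PS}) gives
$$V'=-\tilde s+(\tilde s'-F_y\tilde s)S+\tilde s\,(y'-F)S_y\le-\tilde s\Big(1-2\ve V-cV^2\frac{|S_y|}{S^2}\Big)\,.$$
The bracket is nonnegative if $V\le3B$. Hence $V$ remains at most $2B$, and $s\le4B/S<s_0$. The trajectory therefore cannot reach $s=s_0$ for $t\le T/2$.
\end{proof}

\subsection{Averaged coordinates}

Let $\psi$ be a function on $\R^2$ such that $\psi-y$ is doubly periodic and $\psi_y>0$. The diffeomorphism $(x,y)\mapsto(x,\psi)$ of $\T^2$ has the contact prolongation
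\begin{equation}\label{e:prol}
\hat\psi(x,y,u)=\big(x,\ \psi,\ v\psi+(u-F)\psi_y\big)\,,\qquad\hat\psi^*\eta=\psi_y\,\eta\,.
\end{equation}
It carries adapted coordinates to adapted coordinates with the same $\rho$. We apply this to the averages
$$\psi_T=\frac1T\int_0^T(y_t-\rho t)\,\xd t\,,$$
for which
\begin{equation}\label{e:av}
\pa_y\psi_T=\frac{S_T}{T}\,,\qquad v\psi_T=\frac{y_T-y}{T}=\frac1T\int_0^TF\circ\varphi^t\,\xd t\,.
\end{equation}
In particular, $|v\psi_T-\rho|\le c_0/T$ by (\ref{e:rot}).

\begin{proposition}\label{p:collar}
Every neighbourhood of $\Sigma_i$ contains a neighbourhood which, in suitable adapted coordinates, has the form $U=\T^2\times[\rho-3a,\rho+3a]$ with $|F-\rho|<a$.
\end{proposition}
\begin{proof}
The given neighbourhood contains a set $\{|u-F|\le d\}$. By (\ref{e:prol}), its image under $\hat\psi_T$ contains all points at vertical distance at most $d\min S_T/T$ from the image of $\Sigma_i$. The latter is a graph within $c_0/T$ of $u=\rho$. Take $T$ with $d\min S_T>7c_0$, and put $a=2c_0/T$.
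\end{proof}

We call $U$ a \emph{toric collar}, and from now on we use its coordinates. For $T>0$ and $\tau\in[0,1]$, put
$$\psi^\tau=(1-\tau)y+\tau\psi_T\,,\qquad w^\tau=\pa_y\psi^\tau=1-\tau+\tau S_T/T\,.$$
The maps $\hat\psi^\tau$ do not preserve $U$, so we have to cut them off. The next proposition says that this can be done with a lower bound on the conformal factor which is independent of $T$.

\begin{proposition}\label{p:iso}
For every $T>0$ there is a contact isotopy $\Psi_\tau$, $\tau\in[0,1]$, supported in the interior of $U$, with the following properties.
\begin{itemize}
\item[(a)] The torus $\Psi_\tau(\Sigma_i)$ is the graph of a function $F^\tau$, where $\max|F^\tau-\rho|\le\max|F-\rho|$ and $|F^1-\rho|\le c_0/T$.
\item[(b)] Let $\Psi=\Psi_{1/2}$, $\Psi^*\eta=g\eta$, and $w=w^{1/2}=\frac12(1+S_T/T)$. Then $g\ge1/2$. On the open set where $|u-F|\min(g,w)<a/2$, we have $\Psi=\hat\psi^{1/2}$ and $g=w$.
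\end{itemize}
\end{proposition}
\begin{proof}
The isotopy $\hat\psi^\tau$ is generated by the contact Hamiltonian $k_\tau(x,y)$ defined by $k_\tau(x,\psi^\tau)=\psi_T-y$. For $\tau<1$,
$$(\pa_yk_\tau)(x,\psi^\tau)=\frac{S_T/T-1}{1-\tau+\tau S_T/T}\ge-\frac1{1-\tau}\,.$$
Choose a function $\chi(u)\in[0,1]$ which equals $1$ for $|u-\rho|\le2a$ and has compact support in $|u-\rho|<3a$. Let $\Psi_\tau$ be generated by $\chi k_\tau$.

By (\ref{e:prol}) and (\ref{e:av}), the $u$-coordinate of $\hat\psi^\tau$ on $\Sigma_i$ is $v\psi^\tau=(1-\tau)F+\tau\,v\psi_T$, which is an average of values of $F$. Thus $\hat\psi^\tau(\Sigma_i)$ stays in the region $|u-\rho|<a$, where $\chi=1$. This proves (a).

Write $\Psi_\tau^*\eta=g_\tau\eta$. As $\chi$ does not depend on $y$, (\ref{e:XH}) gives
$$\pa_\tau\log g_\tau=(\chi\,\pa_yk_\tau)\circ\Psi_\tau\ge-\frac1{1-\tau}\,.$$
So $g_\tau/(1-\tau)$ is nondecreasing in $\tau$, and clearly so is $w^\tau/(1-\tau)$. Hence $g\ge1/2$, and $g_\tau\le2g$, $w^\tau\le2w$ for $\tau\le1/2$.

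Let $z$ be a point with $|u-F|\min(g,w)<a/2$. Initially $\Psi_\tau(z)$ lies in the open region $|u-\rho|<2a$. Suppose that it first reaches the boundary of this region at a time $\tau\le1/2$. Up to that time $\Psi_\tau(z)=\hat\psi^\tau(z)$ and $g_\tau(z)=w^\tau(z)\le2\min(g,w)(z)$. By (\ref{e:prol}), the $u$-coordinate of $\Psi_\tau(z)$ then differs from $\rho$ by at most $|v\psi^\tau-\rho|+|u-F|w^\tau<2a$. This contradiction proves (b).
\end{proof}

\section{From contact vector fields to Reeb vector fields}\label{sec:reeb}

Let $N$ be an aperiodic chamber in a closed connected cooriented contact three-manifold $(Y,C)$. We fix disjoint toric collars $U_1,\dots,U_k$ of its boundary tori, with parameters $\rho_i$ and $a_i$. We also fix a contact form $\lambda_0$ on $Y$ which equals $\eta$ on each $U_i$ and satisfies $H=\lambda_0(X)>0$ in the interior of $N$. Hamiltonians are taken with respect to $\lambda_0$, and $\lambda\le\lambda'$ means that $\lambda$ is the product of $\lambda'$ and a function with values in $(0,1]$. Put
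$$N_0=N\setminus\bigcup_i\inte U_i\,,\qquad N[t]=N_0\cup\bigcup_i\{z\in U_i:\ u\le\rho_i+t\}\,.$$

Choose a smooth convex function $\mu$ with $\mu(r)=1$ for $r\le1/2$ and $\mu(r)=r$ for $r\ge2$. Then $\mu\ge1$, and the functions $\mu'$ and $\mu-r\mu'$ are nonnegative and never vanish simultaneously.

Let $\delta>0$ be a rational number with $6\delta<\min a_i$, and put $\rho_i'=\rho_i+5\delta$. Choose a smooth function $G\ge1$ on $Y$ such that
$$G=\mu\Big(\frac{\rho_i'-u}{\delta}\Big)\ \text{ on } U_i\,,\qquad G=1\ \text{ outside } N[5\delta]\,.$$
On the part $u\le\rho_i+3\delta$ of $U_i$ we have $G=(\rho_i'-u)/\delta$, so there
\begin{equation}\label{e:lin}
X_G=\frac1\delta(\pa_x+\rho_i'\pa_y)\,,\qquad\frac{\lambda_0}{G}=p\,(\xd y-\rho_i'\xd x)+\delta\,\xd x\,,\quad\text{where } p=\frac1G\,.
\end{equation}
This is a linear flow of irrational slope on each torus $u=\mathrm{const}$.

\begin{theorem}\label{t:reeb}
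For every $A>0$ there is a contact form $\lambda\le\lambda_0$ on $Y$ such that:
\begin{itemize}
\item[(a)] $\lambda=\lambda_0/G$ outside the interior of $N[\delta]$;
\item[(b)] every closed Reeb orbit of $\lambda$ of period at most $A$ which meets $N[\delta]$ lies in the interior of one of the collars $U_i$, and its class $(m,n)\in H_1(U_i;\Z)=\Z^2$ satisfies $m\ge1$ and $|n/m-\rho_i|\le13\delta$.
\end{itemize}
\end{theorem}
\begin{proof}
We omit the index $i$ when working in a single collar. First we replace $N$ and $X$ by their images under the maps $\Psi_1$ of Proposition \ref{p:iso}, for a large value of $T$. This changes none of $N_0$, $N[t]$, $\lambda_0$, $G$, and $\rho$. So we may assume that $|F-\rho|<\delta$.

Choose a neighbourhood $\mathcal{V}$ of $\pa N$ in $N$, contained in the interiors of the collars, and a constant $c$, such that on $\mathcal{V}$
$$0<\xd x(X)\le c\,,\qquad\Big|\frac{\xd y(X)}{\xd x(X)}-\rho\Big|\le2\delta\,,\qquad|u-F|\le cH\,.$$
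Let $\Lambda$ be a large number, and put
$$T=2cA\Lambda\,,\qquad B=8cA\max G\,.$$
Note that $B$ does not depend on $\Lambda$. Let $\Psi$ be the contactomorphism of $Y$ given in every collar by Proposition \ref{p:iso}(b) for this $T$, and write $\Psi^*\lambda_0=g\lambda_0$. Then $\Psi(N)$ lies in the interior of $N[\delta]$, and the Hamiltonian of $X'=\Psi_*X$ is $H'=(gH)\circ\Psi^{-1}$. We define $\lambda=\lambda_0/K$, where
$$K=G\,\mu(r)\,,\qquad r=\Lambda H'/G\ \text{ on }\Psi(N)\,,\qquad r=0\ \text{ elsewhere}\,.$$
The function $K$ is smooth, because it equals $G$ near $\Psi(\pa N)$. Moreover, $K\ge1$, so $\lambda\le\lambda_0$, and (a) is clear. A contact vector field depends linearly on the first jet of its Hamiltonian, so the Reeb field of $\lambda$ is
\begin{equation}\label{e:reeb}
X_K=\mu'(r)\,\Lambda X'+\big(\mu(r)-r\mu'(r)\big)X_G\,.
\end{equation}
Let $E=N[\delta]\cap\{r\le2\}$. On $N[\delta]\setminus E$ the Reeb field is $\Lambda X'$. We need three facts, valid for large $\Lambda$.

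\smallskip
\emph{1. The pull-back of $X_G$.} Consider the slab $\mathcal{Z}=\{|u-\rho|\le2\delta\}\subset U$. By (\ref{e:prol}), its preimage under $\hat\psi^{1/2}$ satisfies $|u-F|w<3\delta<a/2$. So $\Psi=\hat\psi^{1/2}$ near this preimage, which is therefore $\Psi^{-1}(\mathcal{Z})$. There, by (\ref{e:lin}), the field $\Psi^{-1}_*X_G$ has a positive $\pa_x$-component and the slope
$$\frac{\xd y}{\xd x}=F+\frac{\rho'-v\psi^{1/2}}{w}\,.$$
Since $w\ge1/2$ and $|v\psi^{1/2}-\rho|<\delta$, this slope is within $13\delta$ of $\rho$.

\smallskip
\emph{2. The set $E$ lies in the slabs.} This is clear for $E\setminus\Psi(N)$. Let $z\in N$ and $\Psi(z)\in E$. Then $gH\le2\max G/\Lambda$ at $z$. As $g\ge1/2$, it follows that $z\in\mathcal{V}$ and that $|u-F|g<\delta$ at $z$. By Proposition \ref{p:iso}(b), $g(z)=w(z)$ and $\Psi(z)=\hat\psi^{1/2}(z)\in\mathcal{Z}$.

\smallskip
\emph{3. Trajectories leaving $E$ stay close to the boundary.} At a point $z$ as above we have
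$$HS_T\le2TwH=2TgH\le4T\max G/\Lambda=B\,.$$
By Proposition \ref{p:stab}, the trajectory of $X$ from $z$ stays in $\mathcal{V}$ until $x$ has increased by $T/2$. Hence it stays in $\mathcal{V}$ for at least the time $T/(2c)=A\Lambda$.

\smallskip
Now let $\gamma$ be a closed Reeb orbit of period at most $A$ which meets $N[\delta]$. The boundary of $N[\delta]$ is invariant, so $\gamma\subset N[\delta]$. The orbit meets $E$, since $X'$ has no closed orbits in $\Psi(N)$. Every point of $\gamma\setminus E$ is thus reached from a point of $E\cap\Psi(N)$ by the flow of $X'$ in time at most $A\Lambda$, and so lies in $\Psi(\mathcal{V})$. Consequently, $\gamma$ lies in the interior of a single collar. By (\ref{e:reeb}) and the three facts above, the velocity of $\Psi^{-1}(\gamma)$ belongs everywhere to the convex cone
$$\dot x>0\,,\qquad|\dot y-\rho\dot x|\le13\delta\,\dot x\,.$$
Since $\Psi^{-1}(\gamma)$ is homotopic to $\gamma$ in the collar, this proves (b).
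\end{proof}

\section{Obstructions from embedded contact homology}\label{sec:ech}

\subsection{Orbit sets and holomorphic curves}

We collect here the results on ECH which we need; see \cite{CHP:2019,Hutchings:2014} for the definitions. Let $(Y,\lambda_0)$ be a closed connected contact three-manifold, $C=\ker\lambda_0$. An \emph{orbit set} is a finite collection of closed Reeb orbits with positive multiplicities. Its \emph{class} in $H_1(Y;\Z)$ and its \emph{action} are the sums of the classes and of the periods, counted with multiplicities.

For a nondegenerate form $\lambda$ defining $C$, with the same coorientation, and for $\Gamma\in H_1(Y;\Z)$, the group $ECH(Y,C,\Gamma)$ is the homology of a complex over $\Z/2$ generated by certain orbit sets of class $\Gamma$. It does not depend on $\lambda$ \cite{Taubes:2010}. A nonzero class $\sigma$ has a \emph{spectral invariant} $c_\sigma(\lambda)$, the least number $A$ such that $\sigma$ is represented by orbit sets of action at most $A$. These invariants extend continuously to degenerate forms, and $\lambda\le\lambda'$ implies $c_\sigma(\lambda)\le c_\sigma(\lambda')$ \cite{Hutchings:2011}.

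An almost complex structure $J$ on $\R\times Y$ is \emph{compatible} with $\lambda$ if it is $\R$-invariant, maps the unit vector of $\R$ to the Reeb field, and rotates $C$ positively. The form $\xd\lambda$ is nonnegative on $J$-complex lines and vanishes only on the line containing the Reeb field. For a point $z$ on no closed orbit and a generic compatible $J$, the chain map $\sU$ counts certain $J$-holomorphic curves, possibly disconnected and with multiplicities, which pass through $(0,z)$. If such a curve is asymptotic to orbit sets $\Theta_\pm$ at $\pm\infty$, then the integral of $\xd\lambda$ over it is the difference of their actions. The induced map on homology does not depend on the choices.

We shall call $\lambda$ \emph{admissible} if it is nondegenerate and $\lambda\le2\lambda_0$.

\begin{proposition}\label{p:ech}\
\begin{itemize}
\item[(a)] Let $Z\in H_2(Y;\Z)$ have nonzero Thurston norm. There are $A>0$ and a class $\Gamma$ with $\Gamma\cdot Z\neq0$ such that every admissible form has an orbit set of class $\Gamma$ and action at most $A$.
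\item[(b)] There is a class $\Gamma$ such that for every $\ve>0$ there is $A>0$ with the following property. For every admissible $\lambda$ and every $z$ on no closed orbit, there are a compatible $J$ and a $J$-holomorphic curve $\mathcal{C}$ through $(0,z)$ which is asymptotic to orbit sets of class $\Gamma$ and action at most $A$, and which satisfies $\int_{\mathcal{C}}\xd\lambda<\ve$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) By \cite{Taubes:2010,KLT:2020}, $ECH(Y,C,\Gamma)$ is isomorphic to the Heegaard Floer group $HF^+(-Y,\mathfrak{s}_C+\mathrm{PD}(\Gamma))$, and the Chern class of this spin$^c$ structure is $c_1(C)+2\mathrm{PD}(\Gamma)$. For every closed oriented three-manifold and every class $Z$, the group $HF^+$ has positive rank in some spin$^c$ structure $\mathfrak{s}$ for which $\langle c_1(\mathfrak{s}),Z\rangle$ equals the Thurston norm of $Z$ \cite[Theorem 2.3]{Ni:2011}. Applying this to $Z$ and to $-Z$, we obtain two classes $\Gamma$ with nonzero ECH and with different values of $\Gamma\cdot Z$. Take one with $\Gamma\cdot Z\ne0$, a nonzero $\sigma$ in its ECH, and $A=c_\sigma(2\lambda_0)$.

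(b) Choose $\Gamma$ such that $c_1(C)+2\mathrm{PD}(\Gamma)$ is torsion. There are nonzero homogeneous classes $\sigma_j\in ECH(Y,C,\Gamma)$, $j\ge1$, with $\sU\sigma_{j+1}=\sigma_j$ \cite[Section 2.4]{CHP:2019}. By the Weyl law \cite{CHR:2015}, $c_{\sigma_j}(2\lambda_0)=O(\sqrt j)$. Choose $j$ such that $A=c_{\sigma_{j+1}}(2\lambda_0)<j\ve$. For admissible $\lambda$, represent $\sigma_{j+1}$ by orbit sets of action at most $A$. Since $\sU^j\sigma_{j+1}\neq0$, there are orbit sets $\Theta_j,\dots,\Theta_0$, the first of action at most $A$, in which consecutive terms are connected by curves counted by $\sU$. The actions decrease and are nonnegative, so one of the $j$ differences is smaller than $\ve$.
\end{proof}

The forms of Theorem \ref{t:reeb} may be degenerate, so we shall perturb them, using the following consequence of the Arzel\`a--Ascoli theorem.

\medskip\noindent
$(*)$ \emph{If no orbit set of $\lambda$ of class $\Gamma$ and action at most $A$ meets a given compact set, then the same is true for all forms sufficiently $C^\infty$-close to $\lambda$.}

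\subsection{The Thurston norm of a chamber}

\begin{theorem}\label{t:norm}
Let $N$ be an aperiodic chamber in a closed connected cooriented contact three-manifold $Y$. Then the Thurston norm of $Y$ vanishes on the image of $H_2(N;\Z)$.
\end{theorem}
\begin{proof}
We use the notation of section \ref{sec:reeb}. Suppose that a class $Z$ in this image has nonzero norm, and take $\Gamma$ and $A$ from Proposition \ref{p:ech}(a). The class $Z$ is represented by a cycle in $N_0$, so every orbit set of class $\Gamma$ meets $N_0$. On the other hand, for the form $\lambda$ of Theorem \ref{t:reeb} no closed orbit of period at most $A$ meets $N_0$. By $(*)$, an admissible form close to $\lambda$ has no orbit set of class $\Gamma$ and action at most $A$. This is a contradiction.
\end{proof}

\subsection{Asymptotic directions of a chamber}

\begin{theorem}\label{t:dep}
Let $N$ be an aperiodic chamber in any contact three-manifold, and let $I\subset\{1,\dots,k\}$ be nonempty. Then the asymptotic directions $\br_i$, $i\in I$, are linearly dependent in the quotient $\mathcal{H}$ of $H_1(N;\R)$ by the images of $H_1(\Sigma_j;\R)$, $j\notin I$.
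\end{theorem}
\begin{proof}
Suppose that they are independent. Then there is a class $\phi\in H^1(N;\R)$ with $\phi(\br_i)=1$ for $i\in I$ which vanishes on $\Sigma_j$ for $j\notin I$.

\smallskip
\emph{1. A closed ambient manifold.} Let $N'$ be obtained by adding a thin exterior collar to $N$. Let $Y$ be the double of $N'$, and let $q:Y\to N'$ be the folding retraction. In a trivialization of $\sT Y$, the cooriented plane field $C|_{N'}$ is a map $N'\to S^2$, and composing it with $q$ extends the plane field to $Y$. A cooriented plane field on an oriented three-manifold which is a positive contact structure near a closed set is homotopic, relative to this set, to a contact structure \cite{Eliashberg:1989}, \cite[Theorem 1.1]{BEM:2015}. So $N$ is an aperiodic chamber in a closed contact manifold $Y$, to which $\phi$ extends as $q^*\phi$.

Choose $U_i$ and $\lambda_0$ as in section \ref{sec:reeb}. Represent $q^*\phi$ by a closed one-form $\theta$ such that
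$$\theta=\xd x+b_i(\xd y-\rho_i\xd x)\ \text{ on } U_i\,,\ i\in I\,,\qquad\theta=0\ \text{ on } U_j\,,\ j\notin I\,.$$
Let $\beta$ be the maximum of $|\theta(R_0)|$, where $R_0$ is the Reeb field of $\lambda_0$. As $R_0=\pa_y$ on the collars, $|b_i|\le\beta$.

\smallskip
\emph{2. The constants.} Let $\mathcal{K}$ be the lattice of all tuples of classes $\zeta_i=(m_i,n_i)\in H_1(\Sigma_i;\Z)$, $i\in I$, whose sum is zero in $\mathcal{H}$. The linear map
$$\mathcal{K}\otimes\R\to\R^I\,,\qquad(\zeta_i)\mapsto(n_i-\rho_im_i)\,,$$
is injective, since an element of its kernel has $\zeta_i=m_i\br_i$. Linear maps close to it are uniformly injective. Hence there is $\ve>0$ such that, for all sufficiently small $\delta$,
\begin{equation}\label{e:gap}
\max_{i\in I}|n_i-\rho_i'm_i|\ge4\ve\quad\text{for all nonzero }(\zeta_i)\in\mathcal{K}\,.
\end{equation}
Take $\Gamma$ and $A$ from Proposition \ref{p:ech}(b) for this $\ve$, and put $m_0=2\int_\Gamma\theta+4\beta A$. Only now we fix $\delta$. We take it so small that (\ref{e:gap}) holds, that $13\delta\beta\le1/2$, and that no fraction $n/m$ with $1\le m\le m_0$ lies within $13\delta$ of any $\rho_i$. Let $\lambda$ be given by Theorem \ref{t:reeb} for these $\delta$ and $A$.

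\smallskip
\emph{3. Short orbit sets stay outside.} Put
$$Q_i=\{z\in U_i:\ \rho_i+\delta\le u\le\rho_i+3\delta\}\,,\qquad W=N_0\cup\bigcup_{i\in I}\{z\in U_i:\ u\le\rho_i+3\delta\}\,.$$
By (\ref{e:lin}), the sets $Q_i$ are invariant under the Reeb flow of $\lambda$ and contain no closed orbits. We claim that every orbit set $\Theta$ of class $\Gamma$ and action at most $A$ is disjoint from $W$.

Outside $N[3\delta]$ the Reeb field is $X_G$, and $\theta(X_G)\ge-2\beta$ there. Indeed, off the collars $X_G=R_0$. On the relevant part of $U_i$, $i\in I$, formula (\ref{e:XH}) gives
$$\theta(X_G)=-G_u\big(1+b_i(u-\rho_i)\big)+b_iG\,,$$
where $G\le2$, $G_u\le0$, and $|u-\rho_i|\le5\delta$ whenever $G_u\neq0$. So the orbits of $\Theta$ outside $N[3\delta]$ contribute at least $-2\beta A$ to $\int_\Theta\theta$.

The other orbits of $\Theta$ lie in $N[\delta]$, and Theorem \ref{t:reeb}(b) applies to them. Those in $\inte U_j$, $j\notin I$, miss $W$ and contribute zero. An orbit in $U_i$, $i\in I$, has a class $(m,n)$ with $m\ge1$ and $m>m_0$, and it contributes
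$$m+b_i(n-\rho_im)\ge m/2\,.$$
If there were such an orbit, we would get $\int_\Theta\theta>m_0/2-2\beta A=\int_\Gamma\theta$, which is absurd. This proves the claim.

\smallskip
\emph{4. A holomorphic curve of small area.} No closed orbit meets the invariant sets $Q_i$. The usual genericity argument therefore gives admissible forms $\lambda'$ which are arbitrarily close to $\lambda$ and equal to $\lambda$ on all $Q_i$. By $(*)$, we can choose one for which the claim of step 3 still holds. Say $1\in I$, choose $z\in\inte Q_1$, and let $\mathcal{C}$ be the curve provided by Proposition \ref{p:ech}(b).

The ends of $\mathcal{C}$ are outside $W$. So the part of $\mathcal{C}$ over $W$ is compact and defines a class in $H_2(W,\pa W;\Z)$. Since $W$ is isotopic to $N$, the components $\zeta_i=(m_i,n_i)$, $i\in I$, of the boundary of this class form an element of $\mathcal{K}$. On $Q_i$ the function $p$ of (\ref{e:lin}) increases from $1/4$ to $1/2$, and Stokes' theorem yields
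$$\int_{\mathcal{C}\cap(\R\times Q_i)}\xd\lambda'=\frac14\,(n_i-\rho_i'm_i)\,.$$
The left-hand side lies in $[0,\ve)$. By (\ref{e:gap}), all $\zeta_i$ vanish, and so $\xd\lambda'$ vanishes on the part of $\mathcal{C}$ over $Q_1$. This part is then tangent to the plane spanned by the $\R$-direction and the Reeb field, so $p$ is locally constant on it. The irreducible component of $\mathcal{C}$ through $(0,z)$ therefore lies entirely over the torus $p=p(z)$ and has no ends. But an exact symplectic manifold contains no nonconstant closed holomorphic curves.
\end{proof}

\begin{corollary}\label{c:inj}
For every boundary torus of an aperiodic chamber $N$, the map $H_1(\Sigma_i;\R)\to H_1(N;\R)$ is injective. In particular, $N$ has at least two boundary components, and all of them are incompressible.
\end{corollary}
\begin{proof}
Otherwise there is a class in $H_2(N,\pa N;\Z)$ whose boundary is a nonzero class $\zeta\in H_1(\Sigma_i;\Z)$. The dual class in $H^1(N;\R)$ vanishes on the other boundary tori. Its value on $\br_i$ is $\pm\zeta\cdot\br_i$, which is nonzero because $\rho_i$ is irrational. This contradicts Theorem \ref{t:dep} for $I=\{i\}$. Finally, the kernel of $H_1(\pa N;\R)\to H_1(N;\R)$ has dimension $k$, so $k\ge2$.
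\end{proof}

\section{Periodic orbits of contact Hamiltonian systems}\label{sec:main}

Recall that a closed orientable three-manifold is a connected sum of graph manifolds if and only if none of its prime summands has a hyperbolic piece in its geometric decomposition.

\begin{theorem}\label{main}
Let $(M,C)$ be a closed connected contact three-manifold, not necessarily coorientable, and let $X$ be a contact vector field on $M$ with no zeros and no closed orbits. Then the zero level of its Hamiltonian is a nonempty union of incompressible tori, and:
\begin{itemize}
\item[(a)] at least one of these tori is non-separating;
\item[(b)] $M$ is a connected sum of graph manifolds;
\item[(c)] if $M$ is Seifert fibred, then its Euler number is zero.
\end{itemize}
\end{theorem}
\begin{proof}
If $\Sigma$ were empty, $X$ would be a Reeb field, contrary to the theorem of Taubes \cite{Taubes:2007}. By Proposition \ref{p:zero}, $\Sigma$ is a finite union of tori. Note that the lift of $X$ to any finite cover again has no periodic orbits.

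Assume first that $C$ is coorientable. The Hamiltonian changes sign across $\Sigma$, so the closures of the components of $M\setminus\Sigma$ are aperiodic chambers. By Corollary \ref{c:inj}, the tori are $\pi_1$-injective in the adjacent chambers, hence in $M$. Consider the finite graph whose vertices are the chambers and whose edges are the tori. By the same corollary, all vertices have degree at least two. So the graph contains a cycle, which proves (a).

If $C$ is not coorientable, incompressibility follows by passing to the cooriented double cover. Moreover, $\Sigma$ is Poincar\'e dual to $w_1(\sT M/C)\neq0$, so one of its components is non-separating. In the rest of the proof we may replace $M$ by finite covers, and we assume that $C$ is cooriented.

\smallskip
(b) Suppose that a prime summand $M_1$ of $M$ has a hyperbolic piece $P$. Some finite cover of $P$ has a nonzero class in first real cohomology which vanishes on the boundary. This is due to Agol \cite{Agol:2013} if $P$ is closed, and to Cooper, Long, and Reid \cite{CLR:1997} otherwise. The property passes to further finite covers, and every finite cover of $P$ is covered by a piece of some finite cover of $M_1$ \cite[Theorem A]{Wilton:2010}. So we may assume that $P$ itself has this property. By duality, there is a closed oriented surface $Z\subset\inte P$ whose class in $H_2(P,\pa P;\R)$ is nonzero.

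Let $\kappa:M\to M_1\to P/\pa P$ collapse the other summands and then the other pieces. (If $P=M_1$, the second map is the identity.) The restriction of $\kappa$ to a sphere is null-homotopic, since $M_1$ is aspherical. The same holds for an incompressible torus. Indeed, its fundamental group is conjugate into a free factor of $\pi_1(M)$, so it maps to $\pi_1(M_1)$ either trivially or injectively, and a $\pi_1$-injective map of a torus to $M_1$ can be homotoped off the interior of $P$.

A class of Thurston norm zero is a sum of classes of spheres and incompressible tori. Since $\kappa_*[Z]\neq0$, the norm of $[Z]$ in $M$ is nonzero. On the other hand, the class in $H^1(M;\Z)$ dual to $Z$ is pulled back by $\kappa$, so it vanishes on $\Sigma$. By the Mayer--Vietoris sequence, $[Z]$ is a sum of classes coming from the chambers. Its norm is then zero by Theorem \ref{t:norm}, a contradiction.

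\smallskip
(c) Suppose that the Euler number is nonzero. As $\pi_1(M)$ contains $\Z^2$, we may assume that $M$ is an oriented circle bundle over a closed oriented surface of positive genus, with Euler number $e\neq0$. An incompressible two-sided surface in $M$ is isotopic to a horizontal or a vertical one \cite{Hatcher}, and there are no horizontal ones. So we may assume that $\Sigma$ is a union of fibres, and every chamber is then a trivial bundle over a surface with boundary.

Choose a section over the base of each chamber. Let $\ell_i$ be its oriented boundary on $\Sigma_i$, and let $\omega$ be the class of the fibre. Being irrational, $\br_i$ is a nonzero multiple of $\ell_i+t_i\omega$ for some real $t_i$. Up to a factor, the only relation between $\omega$ and the $\ell_i$ in the homology of the chamber is $\sum\ell_i=0$. So Theorem \ref{t:dep}, with $I=\{1,\dots,k\}$, gives $\sum t_i=0$ for every chamber.

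Each torus has two sides, with data $\ell,t$ and $\ell',t'$, where $\ell+\ell'=n\omega$ for an integer $n$. The sum of these integers over all tori is $\pm e$. Both sides determine the same asymptotic line, so $\ell'+t'\omega=-(\ell+t\omega)$, that is, $t+t'=-n$. Summing over all tori, we get $e=0$.
\end{proof}

\begin{corollary}
Every contact vector field, for every contact structure, has a zero or a closed orbit on each of the following closed three-manifolds: rational homology spheres (in particular $S^3$), manifolds without incompressible tori, manifolds with a hyperbolic piece, and manifolds with $\mathrm{Nil}$ or $\widetilde{\mathrm{SL}}_2$ geometry.
\end{corollary}

Let us now return to the canonical phase spaces of contact mechanics \cite{Grabowska:2022,Grabowska:2022a}. For a closed surface $Q$ with $\chi(Q)\ne0$, the cosphere bundle and its quotient $\mathbb{P}\sT^*Q$ are circle bundles with nonzero Euler number. So every contact Hamiltonian system on them has a periodic orbit. In the homogeneous symplectic language this reads as follows.

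\begin{corollary}
Let $Q$ be a closed connected surface with $\chi(Q)\neq0$, and let $\hat H$ be a smooth function on $\sT^*Q\setminus0_Q$, positively homogeneous of degree one. Then some trajectory of $\hat H$ satisfies $\big(q(T),p(T)\big)=\big(q(0),s\,p(0)\big)$ for some $T>0$ and $s>0$.
\end{corollary}

No sign or convexity condition on $\hat H$ is needed, and the statement is false for $Q=\T^2$ by Example \ref{ex:torus}. Since Theorem \ref{t:dep} concerns a single chamber, it also applies to the noncompact phase spaces of systems with one degree of freedom.

\begin{corollary}
Let $L$ be a line bundle over $\R$ or $S^1$. If the zero level of a contact Hamiltonian on $\sJ^1L$ has a compact component, then the system has an equilibrium or a closed trajectory.
\end{corollary}
\begin{proof}
Suppose that it has neither. The manifold $\sJ^1L$ is diffeomorphic to $\R^3$ or $S^1\times\R^2$, so every torus in it bounds a compact region. The region bounded by a compact component of $\Sigma$ contains finitely many components of $\Sigma$, all of them tori. An innermost one bounds an aperiodic chamber with connected boundary, contrary to Corollary \ref{c:inj}.
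\end{proof}

The last example shows that dimension three is essential, even for standard spheres.

\begin{example}
Let $n\ge4$ be even. Choose a vector field $\xi$ on $S^{n-1}$ without periodic orbits \cite{Kuperberg:1994,Wilson:1966}, and extend it to $\R^n\setminus\{0\}$ homogeneously of degree one. Let $\chi(q,p)$ be a smooth function on $\R^{2n}\setminus\{0\}$, homogeneous of degree zero, supported in $|p|<|q|$, and equal to $1$ near $p=0$. The Hamiltonian
$$\langle q,p\rangle+\ve\,\chi(q,p)\langle p,\xi(q)\rangle+\ve\,\chi(p,q)\langle q,\xi(p)\rangle$$
is homogeneous of degree two, so it induces a contact vector field on the standard sphere $S^{2n-1}$. Its equations have the form $\dot q=q+O(\ve|q|)$, $\dot p=-p+O(\ve|p|)$. For small $\ve>0$, the ratio $|q|/|p|$ therefore increases strictly outside the two spheres $p=0$ and $q=0$. On these spheres the induced fields are $\ve\xi$ and $-\ve\xi$. So there are no periodic orbits.
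\end{example}

\section{Concluding remarks}

We have shown that, on all closed three-manifolds outside a restricted class, the existence of periodic orbits is a property of every contact Hamiltonian system, whether or not the Hamiltonian vanishes and whether or not the contact structure is coorientable. The analytic ingredient is Theorem \ref{t:reeb}. It replaces an aperiodic chamber by a Reeb flow whose short orbits avoid the chamber away from its boundary, while the contact form stays below a fixed one. It holds for all irrational rotation numbers, including Liouville ones.

The classification of the exceptions remains open. Our method stops when the asymptotic directions of every chamber are linearly dependent, as they are in Example \ref{ex:torus}. Then either the lattice estimate (\ref{e:gap}) or the homological control of the orbits near the boundary fails. This leaves undecided, for instance, the products of $S^1$ with hyperbolic surfaces and the torus bundles with hyperbolic monodromy. We know of no example on a closed three-manifold other than the three-torus, and it would be interesting to know whether there is one.

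\end{document}
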